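\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\F{{\bf F}}
\def\CO{\mathcal{O}}
\def\CM{\mathcal{M}}
\def\gl{{\rm GL}}
\def\ind{{\rm ind}}
\def\Vbar{\overline{V}}
\def\eps{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title{Reductions modulo $2$ of two-dimensional crystalline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed formula for the semisimplified reduction of every irreducible two-dimensional crystalline representation of $G_{\Q_2}$. In even weight we deduce an explicit rule for the reduction at every non-integral slope, and so obtain a $2$-adic substitute for the conjecture of Breuil, Buzzard and Emerton.
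\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Breuil \cite{Br} introduced the use of the $p$-adic Langlands correspondence to compute reductions of two-dimensional crystalline representations of $G_{\Q_p}$. Up to twist, the irreducible ones are the representations $V_{k,a}$ with Hodge--Tate weights $0,k-1$ and Frobenius polynomial $X^2-aX+p^{k-1}$. Here $k\ge2$, $a\in\overline{\Q}_p$ and $v(a)>0$, where $v(p)=1$. The problem is to describe the semisimplified reduction $\Vbar_{k,a}$ in terms of $k$ and $a$.

For odd $p$ there are many results in restricted ranges of slopes; see \cite{BGV,GM} for recent ones. Breuil, Buzzard and Emerton conjectured that $\Vbar_{k,a}$ is irreducible if $p$ is odd, $k$ is even and $v(a)\notin\Z$ \cite[Conj.~4.1.1]{BG}. Liu, Truong, Xiao and Zhao \cite{LTXZ} proved this for $p\ge11$ under a genericity hypothesis, using the ghost series of Bergdall and Pollack \cite{BP}; see \cite{Wa} for non-generic cases of their ghost theorem.

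Much less is known for $p=2$. The reduction has been determined for $v(a)>\fl{(k-1)/2}$ \cite{BLZ,BL}, and by Bhattacharya and Venugopal \cite{BV} for $v(a)\le1$. Individual cases can be computed with the algorithm of \cite{Ro}.

We treat all weights and all slopes for $p=2$. In this case $\Vbar_{k,a}$ has trivial determinant. It is therefore either the irreducible representation $\ind(\omega_2)$ or a sum $\mu_\lambda\oplus\mu_{\lambda^{-1}}$ of unramified characters, with $\lambda\in\overline{\F}_2^\times$. Put $r=k-2$, let $\zeta$ be a primitive cube root of unity, and define operators on polynomials $P(z)$ of degree at most $r$ by
$$wP=z^rP(2/z),\qquad AP=(-1)^rP(2-2z),\qquad BP=(1-z)^rP\Big(\frac{2z}{z-1}\Big).$$
Let $T_i=w+\zeta^iA+\zeta^{2i}B$ for $i=0,1$, and form the rational function
$$\tau_k(X)=\frac{\det(X-T_0)\det(X+T_1)}{\det(X^2-T_0T_1)}.$$

\begin{thm}\label{thm:A}
Let $k\ge2$ and $v(a)>0$. If $\tau_k(a)\in\overline{\Z}_2$, then $\Vbar_{k,a}\cong\mu_\lambda\oplus\mu_{\lambda^{-1}}$, where $\lambda+\lambda^{-1}$ is the reduction of $\tau_k(a)$. Otherwise, and in particular at a pole, $\Vbar_{k,a}\cong\ind(\omega_2)$.
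\end{thm}

For example,
$$\tau_4=\frac{(X-8)(X-1)}{X^2+14},\qquad \tau_5=\frac{(X^2-114)(X+5\zeta-5\zeta^2)}{X(X^2+42)},$$
in agreement with \cite[Thms.~1.1, 1.3]{BV}.

When $k$ is even we can say how the answer depends on the slope. Write $t_+=\max(t,0)$, and put
$$d_m=\fl{4m/3}+1,\qquad h_m=2m+1,\qquad d_m^*=2h_m-d_m=\lceil8m/3\rceil+1,$$
$$g_n(y)=2^{\beta_n}\prod_{m\ge1}(y-m)^{\min(n-d_m,\,d_m^*-n)_+},\qquad \beta_n=\sum_{m\ge0}(n-d_m^*)_+.$$

\begin{thm}\label{thm:B}
Let $k=2m+2$ and $d=d_m$. Let $s_1\le\dots\le s_d$ be the slopes of the lower convex hull of the points $(n,v(g_n(m)))$, $0\le n\le d$.
\begin{enumerate}
\item The $s_j$ are integers.
\item Suppose that $v(a)>0$ is not one of the $s_j$. Then $\Vbar_{k,a}$ is irreducible if $\#\{j: s_j<v(a)\}$ is odd, and trivial if this number is even.
\item If $s_j>0$, then for all but finitely many $\lambda$ there is an $a$ with $v(a)=s_j$ and $\Vbar_{k,a}\cong\mu_\lambda\oplus\mu_{\lambda^{-1}}$.
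\end{enumerate}
\end{thm}

Buzzard and Gee \cite[\S4.1]{BG} note that the conjecture above fails for $p=2$ when $k\equiv4\bmod6$ and $v(a)$ is large. Theorem~\ref{thm:B} lists all the failures and shows what remains true.

\begin{cor}\label{cor:C}
Let $k\ge4$ be even. For each integer $j\ge0$, the representation $\Vbar_{k,a}$ is constant on the annulus $j<v(a)<j+1$, and is either irreducible or trivial there. On $1<v(a)<2$ it is trivial if and only if $4\mid k$.
\end{cor}

Theorem~\ref{thm:A} covers odd $k$ as well, but in that case we do not obtain a list of slopes like the one in Theorem~\ref{thm:B}.

In \S\ref{sec:gen} we recall what we need of the $2$-adic Langlands correspondence. In \S\ref{sec:det} we prove Theorem~\ref{thm:A} by taking homology for a group acting on the Bruhat--Tits tree. In \S\ref{sec:fam} we put the resulting operators into a family over the even weights. In \S\ref{sec:ghost} we study the polygon of the $g_n$, which form a ghost series in the sense of \cite{BP} up to constant factors. In \S\ref{sec:minors} we show that it bounds the minors of the family, and in \S\ref{sec:even} we prove Theorem~\ref{thm:B} and its corollary.

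The plan of \S\ref{sec:minors} is due to \cite{LTXZ}: one bounds ranks at classical weights, expands minors with an auxiliary function $\eta$, and interpolates. The estimates there need $p\ge11$, so we prove the ones we use from scratch.

\section{Generalities on the $2$-adic correspondence}\label{sec:gen}
Let $E$ be a sufficiently large finite extension of $\Q_2$, with ring of integers $\CO$, uniformizer $\varpi$ and residue field $\F$. We extend $v$ to polynomials in a variable $x$ by the Gauss valuation. The \emph{slopes} of a polynomial in $X$ are the valuations of its roots.

Let $V$ be the space of polynomials of degree at most $r$ over $E$, and $V^\circ$ the lattice of those with coefficients in $\CO$. A matrix $\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)$ acts by $P\mapsto(\beta z+\delta)^rP(\frac{\alpha z+\gamma}{\beta z+\delta})$. Put
$$\sigma=\begin{pmatrix}0&1\\-1&-1\end{pmatrix},\qquad w=\begin{pmatrix}0&1\\2&0\end{pmatrix}.$$
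Then $\sigma^3=1$ and $w^2=2$, and on $V$ we have $\sigma w=A$ and $\sigma^2w=B$.

Write $I(\cdot)$ for compact induction from $\gl_2(\Z_2)\Q_2^\times$ to $\gl_2(\Q_2)$, where the scalar $2$ is made to act trivially. In the usual notation the Hecke operator on $I(V)$ is
\begin{equation}\label{eq:hecke}
T[g,P]=\sum_{j=0}^2[g\sigma^jw,\,w\sigma^{-j}P].
\end{equation}
Let $\Theta$ be the image of $I(V^\circ)$ in $I(V)/(T-a)$, and put $\pi(\lambda)=I(\F)/(T-\lambda)$. The representation $\pi(\lambda)$ is irreducible for $\lambda\ne1$, and $\pi(1)$ is an extension of the trivial representation by the Steinberg representation \cite{BaL,Br}. We call $a$ \emph{exceptional} if $a^2\in\{0,\,2^{k+1},\,9\cdot2^{k-2}\}$.

\begin{thm}[{\cite{BB}, \cite[Thm.~A]{Be}; see also \cite[\S2.1]{BV}}]\label{thm:LL}
If $a$ is not exceptional, then $\Theta/\varpi\Theta$ has finite length. Its Jordan--H\"older factors are those of $\pi(0)$ if $\Vbar_{k,a}$ is irreducible, and those of $\pi(\lambda)\oplus\pi(\lambda^{-1})$ if $\Vbar_{k,a}\cong\mu_\lambda\oplus\mu_{\lambda^{-1}}$.
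\end{thm}

The exceptional values are handled by the following well-known fact.

\begin{lem}\label{lem:const}
For fixed $k$, the function $a\mapsto\Vbar_{k,a}$ is locally constant on $\varpi\CO$.
\end{lem}
\begin{proof}
Reduce a lattice in $V_{k,a}$, and take the generic fibre of its crystalline lifting ring of weights $0,k-1$. This space is smooth, and the trace and determinant of the crystalline Frobenius are analytic functions on it \cite[\S\S2.5--2.7, Thm.~3.3.8]{Ki}. A self-extension of an admissible filtered $\varphi$-module is admissible, so these two functions have independent differentials at $V_{k,a}$. Hence they take the values $(a',2^{k-1})$ for every $a'$ near $a$. The representation at such a point is $V_{k,a'}$.
\end{proof}

\section{The determinant formula}\label{sec:det}
\subsection{Homology}
Let $\Delta$ be the free product of cyclic groups of orders $3$ and $2$, with generators mapping to $\sigma$ and $w$ in $\gl_2(\Q_2)/2^{\Z}$. In the Bruhat--Tits tree, $\sigma$ permutes the three edges at the standard vertex cyclically, and $w$ reverses one of them. So $\Delta$ is transitive on vertices, with stabilizer $\br\sigma$.

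Let $\CO\br x$ be the $\varpi$-adic completion of $\CO[x]$. Let $\Delta$ act on $W=\CO\br x^2$, with basis $f_0,f_1$, by
$$\sigma\mapsto\begin{pmatrix}1&0\\0&\zeta\end{pmatrix},\qquad w\mapsto J=\begin{pmatrix}x&1\\1-x^2&-x\end{pmatrix}.$$
For an $\CO[\Delta]$-module $N$ put $H_i(N)=H_i(\Delta,N\otimes_\CO W)$. The module $W$ is free over $\CO\br x[\br w]$, and $3$ is invertible. The Mayer--Vietoris sequence therefore gives $H_i(N)=0$ for $i\ge2$, and an exact sequence
\begin{equation}\label{eq:MV}
0\to H_1(N)\to N\otimes W\to(N\otimes W)_\sigma\oplus(N\otimes W)_w\to H_0(N)\to0.
\end{equation}

By Shapiro's lemma, $H_1(I(N))=0$ and $H_0(I(N))=(N\otimes W)^\sigma$. By \eqref{eq:hecke}, $T$ acts on $H_0(I(V))$ as the restriction of
$${\bf T}=(1+\sigma+\sigma^2)(w\otimes J)=\begin{pmatrix}T_0&0\\0&T_1\end{pmatrix}J.$$
Let $D(X,x)$ be the characteristic polynomial of this restriction. It differs from that of ${\bf T}$ by a power of $X$, so
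\begin{equation}\label{eq:tau}
\tau_k(X)=D(X,1)/D(X,0).
\end{equation}

\begin{prop}\label{prop:div}
Suppose that $a$ is not exceptional. Then $cD(a,x)\in\CO[x]$ for some $c\in E^\times$, with reduction $x$ if $\Vbar_{k,a}$ is irreducible, and $(x-\lambda)(x-\lambda^{-1})$ if $\Vbar_{k,a}\cong\mu_\lambda\oplus\mu_{\lambda^{-1}}$.
\end{prop}
\begin{proof}
On $H_0(I(\F))=\F[x]$ the operator $T$ is multiplication by $3x=x$. Since $T-\lambda$ is injective on $I(\F)$, we get $H_1(\pi(\lambda))=0$ and $H_0(\pi(\lambda))=\F[x]/(x-\lambda)$.

In $H_0(\F)$ we have $f_1=\zeta f_1$ and $f_1=f_0-xf_1$, so $H_0(\F)=0$. The middle map of \eqref{eq:MV} is then a surjection of free $\F[x]$-modules of rank two, so $H_1(\F)=0$. Hence the Steinberg representation has the same homology as $\pi(1)$.

Theorem~\ref{thm:LL} now shows that $H_1(\Theta/\varpi\Theta)=0$. It also shows that $H_0(\Theta/\varpi\Theta)$ is finite-dimensional, and that $x$ has the stated characteristic polynomial on it.

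Thus the finitely generated $\CO\br x$-module $H_0(\Theta)$ has no $\varpi$-torsion and is finite modulo $\varpi$. So it is free of finite rank over $\CO$. Moreover $H_0(\Theta)[1/2]$ is the cokernel of $T-a$ on $H_0(I(V))$, which is free over the principal ideal domain $E\br x$. Therefore $D(a,x)$ is the characteristic polynomial of $x$ on $H_0(\Theta)$ times a unit of $E\br x$. Such a unit is a constant times an element of $1+\varpi\CO\br x$.
\end{proof}

\subsection{Consequences}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
For non-exceptional $a$, evaluate Proposition~\ref{prop:div} at $x=1$ and $x=0$, and use \eqref{eq:tau}. In characteristic $2$ we have $(1-\lambda)(1-\lambda^{-1})=\lambda+\lambda^{-1}$. The exceptional values follow from Lemma~\ref{lem:const}, since the reduction of $\tau_k(a)$ in ${\bf P}^1(\overline{\F}_2)$ is also locally constant.
\end{proof}

\begin{cor}\label{cor:parity}
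Suppose that $v(a)>0$ is not a slope of $D(X,x)$, and that exactly $n$ slopes are smaller than $v(a)$. Then $\Vbar_{k,a}$ is irreducible if $n$ is odd, and trivial if $n$ is even.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:const} we may assume that $a$ is not exceptional. Write $D=\sum_jt_j(x)X^{d-j}$. The term $t_n(x)a^{d-n}$ strictly dominates in $D(a,x)$. Conjugation by ${\rm diag}(1,-1)$ takes $J(x)$ to $-J(-x)$, so $t_n(-x)=(-1)^nt_n(x)$. The reduction in Proposition~\ref{prop:div} therefore involves only powers of $x$ with the parity of $n$.
\end{proof}

\section{A family of operators}\label{sec:fam}
From now on the weight is even. Our task is to find the slopes of $D(X,x)$.

\subsection{Construction}
Put $s=1-z$, $u=z^2/2$ and $t=u-z$, so that $s^2=1+2t$. Let $y$ be an indeterminate, and let $\Lambda$ be the ring $\Z_2[\zeta][y][[u]]\oplus\Z_2[\zeta][y][[u]]z$. It has the topological basis $b_j=z^j/2^{\fl{j/2}}$, that is $1,z,u,zu,\dots$. It contains
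$$s^{2y}=1+2q(t),\qquad q(t)=\sum_{n\ge1}2^{n-1}\binom yn t^n.$$
For a polynomial $P$ and $i=0,1$, put
$$U_iP=\zeta^iP(2s)+\zeta^{2i}s^{2y}P(-2z/s).$$
Then $U_ib_j\in2^{\lceil j/2\rceil}\Lambda$. At $y=m$ we have $U_i=T_i-w$ on polynomials of degree at most $r=2m$.

Let $U$ be the matrix of $U_0\oplus U_1$ in the basis $(b_j)$. We give the row belonging to $b_j$ in the $i$-th summand the number $2j+i$, and the corresponding column the number $2j+1-i$.

\begin{lem}\label{lem:rank}
For $m\ge1$ there is a matrix $R$ such that $U(m)-R$ has rank at most $d_m$, the entries of $R$ are divisible by $2^m$, and $R_{jj'}=0$ if $j+j'<4m+1$. Moreover, in weight $2m+2$ the polynomial $D$ has degree $d_m$ in $X$.
\end{lem}
\begin{proof}
The eigenvalues of $\sigma$ on $V$ are $\zeta^{2j}$ with $|j|\le m$. So $(V\otimes W)^\sigma$ has rank $2m+1-\fl{(2m+2)/3}=d_m$, and this bounds the rank of $T_0\oplus T_1$. Let $R$ act as $-w$ on $b_j$ for $j\le2m$, and as $U(m)$ on the other $b_j$. It has the stated properties because $wb_j=2^mb_{2m-j}$.
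\end{proof}

Fix an even integer $M$, large compared with the weights under consideration. Let $U^{(M)}$ be the submatrix of $U$ belonging to the $b_j$ with $j<2M$. View it as an endomorphism of $(\Lambda/u^M)^2$, and put
$$C_n={\rm tr}\,\wedge^n(U^{(M)}J)\in\Z_2[\zeta][x,y].$$
This is a $\Z[x]$-linear combination of $n\times n$ minors of $U$.

\subsection{Reduction modulo $2$}
For $m\ge0$, the numbers $d_m$ run through the positive integers not divisible by $4$. The numbers $d_m^*$ run through those congruent to $1,4,7$ modulo $8$. The exponent of $y-m$ in $g_n$ is
\begin{equation}\label{eq:exp}
(n-d_m)_+-2(n-h_m)_++(n-d_m^*)_+.
\end{equation}
So the second differences of $\deg g_n$ are $0,1,-1,1,-1,1,0,0$ for $n\equiv1,\dots,8\bmod8$. This gives
\begin{equation}\label{eq:deg}
\deg g_{8l+1}=4l^2+l,\quad\deg g_{8l+4}=4l^2+4l+1,\quad\deg g_{8l+7}=4l^2+7l+3.
\end{equation}

In the rest of this section, $q^*$ denotes either $q(u)$ or $q(u)+u$ modulo $2$. The choice may differ at each occurrence.

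\begin{lem}\label{lem:hankel}
Let $\mathcal H_j$ be the determinant of the first $j$ terms of $1,q^*,u,uq^*,u^2,\dots$ in $\F_2[y][[u]]/u^j$. Then $\mathcal H_j$ has degree $\fl{j^2/4}$ in $y$.
\end{lem}
\begin{proof}
The coefficient of $u^n$ in $q^*$ has degree at most $n$ in $y$. It contains $y^n$ exactly when $n$ is a power of $2$, that is, when the Catalan number ${\rm Cat}_{n-1}$ is odd. Put $l=\fl{j/2}$. After removing the monomial columns, we see that $\deg\mathcal H_j\le l(j-l)$, and that the coefficient of $y^{l(j-l)}$ is $\det({\rm Cat}_{j-2l+i+i'})_{0\le i,i'<l}$. Since $j-2l$ is $0$ or $1$, this classical Hankel determinant equals $1$.
\end{proof}

\begin{prop}\label{prop:gauss}
\begin{enumerate}
\item Every $n\times n$ minor of $U$ is divisible by $2^{\beta_n}$.
\item If $n\equiv1,4,7\bmod8$, then for $x=0$ or for $x=1$ the reduction of $2^{-\beta_n}C_n$ is non-zero of degree $\deg g_n$ in $y$.
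\end{enumerate}
\end{prop}
\begin{proof}
Write $q=q(t)$ and $U_1'=\zeta^{-1}U_1$. We have
\begin{align*}
U_1'(1)&=-\zeta^2+2\zeta q,& U_1'(z)&=2(1+\zeta^2z)-4\zeta(u+zq)/s,\\
U_1'(u)&=2s^2+4\zeta us^{2y-2},& U_1'(zu)&=4s^3-8\zeta zus^{2y-3}.
\end{align*}
The substitutions $z\mapsto2s$ and $z\mapsto-2z/s$ send $t$ to $-2zs$ and $2z/s^2$ respectively. We obtain the following table, in which an entry $2^eF$ is correct modulo $2^{e+1}$.
$$\begin{array}{c|l||c|l}
P&U_0P&P&U_1'P\\\hline
1&2(1+q)&1&\zeta^2\\
z&2\cdot1&z&2(1+\zeta^2z)\\
t&4(u+zu+zq)&u+2\zeta&4(z+\zeta^2(u+q))\\
tz&4z&zu+2\zeta z-4&8(z+\zeta(u+q)+\zeta^2zq)
\end{array}$$
The same substitutions show that $U_i(t^{2l}P)$ is $8^lu^ls^{2l}$ times $U_iP$ with $y$ replaced by $y-3l$. Modulo $2$, this replacement turns $q$ into $q(u)+lu+(y+l)z$.

The polynomials $t^{2l}P$, with $P$ taken from the table, are the columns of an integral unitriangular matrix $P_i$. Thus $U_i=Y_iE_iP_i^{-1}$ with $Y_i$ integral and $E_i$ diagonal. The valuations of the entries of $E_0$ are $3l+(1,1,2,2)$, and those of $E_1$ are $3l+(0,1,2,3)$, for $l\ge0$. The $n$ smallest of all these numbers add up to $\beta_n$. This proves (1).

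For $n=8l+1$, $8l+4$ and $8l+7$, the set of the $n$ smallest is unique. It consists of the first $n_i$ entries of $E_i$, where $(n_0,n_1)$ is $(4l,4l+1)$, $(4l+2,4l+2)$ and $(4l+4,4l+3)$ respectively. So $2^{-\beta_n}C_n$ is congruent to the corresponding principal minor of $(P_0\oplus P_1)^{-1}J(Y_0\oplus Y_1)$.

We now work modulo $2$, where $z^2=0$ and $t^2=u^2$. The matrix $P_1$ is the identity. The columns of $P_0$ after the first $2j$ span the ideal $(t^j)$.

Triangular column operations turn the columns of $Y_1$ into $u^j\cdot(1,z,q^*,zq^*)$ for $j\ge0$. Separating even and odd rows, we see that its leading minor of size $n'$ is $\mathcal H_{\lceil n'/2\rceil}\mathcal H_{\fl{n'/2}}$, up to a non-zero constant. For $n'=2j$ we get the same determinant in $\Lambda/(2,t^j)$ as in $\Lambda/(2,u^j)$, because the two quotients have the same graded pieces for the ideal $(z)$.

Each complete block of four columns of $Y_0$ is equivalent to $u^j\cdot(1,z,q^*,u+zq^*)$. The first two columns of the next block are equivalent to $u^l$ and $u^l(q^*+(y+l)z)$. The resulting matrices are block triangular for the even and odd rows. So the leading minors of $Y_0$ of sizes $4l$ and $4l+2$ are $\mathcal H_{2l}\mathcal H_{2l}$ and $(y+l)\mathcal H_{2l+1}\mathcal H_{2l+1}$.

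For odd $n$ take $x=1$; then $J$ is triangular and $4\mid n_0$. For even $n$ take $x=0$; then $J$ exchanges the two summands. In both cases our principal minor is the product of the leading minors of $Y_0$ and $Y_1$ of sizes $n_0$ and $n_1$. By Lemma~\ref{lem:hankel}, its degree is the one in \eqref{eq:deg}.
\end{proof}

\section{The ghost polygon}\label{sec:ghost}
A \emph{point} is a pair $\xi=(c,\rho)$ with $c\in\Z$ and $\rho\ge0$ real. It defines a valuation on rational functions of $y$ by $v_\xi(\sum a_j(y-c)^j)=\min_j(v(a_j)+j\rho)$. We write $\br m=\br m_\xi=v_\xi(y-m)$.

To break ties we introduce a rational parameter $\eps\ge0$, and put
$$\Gamma_n(\xi)=v_\xi(g_n)+\eps n(n-1)/2,\qquad\gamma_n=\Gamma_n-\Gamma_{n-1},\qquad\kappa_n=\gamma_{n+1}-\gamma_n.$$
Let $L_n(\xi)$ be the lower convex hull of the sequence $\Gamma_n(\xi)$, and put $e_n=\Gamma_n-L_n\ge0$. Vertices and edges refer to this hull; a vertex is an index at which its slope changes.

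An integer $y_0\ge0$ is regarded as the point $(y_0,\rho)$ with $\rho$ large. Any bounded part of the hull is then independent of $\rho$, and can be computed from the numbers $v(g_n(y_0))$.

By \eqref{eq:exp},
\begin{equation}\label{eq:kappa}
\kappa_j=\eps+\sum_{d_m=j}\br m+\sum_{d_m^*=j}(1+\br m)-2\sum_{h_m=j}\br m\qquad(j\ge1).
\end{equation}
The terms with $m=0$ add up to a constant. We call $d_m$, $h_m$ and $d_m^*$ the \emph{corners} of $m$.

\subsection{Estimates around a weight}
Fix $m\ge1$ and put $h=h_m$. For $\ell\ge1$ let $l=\fl{(\ell-1)/2}$ and
$$I_\ell=\{m'\in\Z:|d_{m'}-h|<\ell\}.$$
This set consists of $\ell+l$ consecutive integers. Define $\nu_\ell=\max_{m'\in I_\ell}v(m'-m)$ and
$$\delta_\ell(\rho)=\sum_{m'\in I_\ell}\min(\rho,v(m'-m))-2\sum_{j=1}^l\min(\rho,v(j))+\eps(\ell-\tfrac12).$$
Put $\delta_\ell=\delta_\ell(\infty)$. Both $\nu_\ell$ and $\delta_\ell$ are finite exactly when $\ell\le h-d_m$.

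\begin{lem}\label{lem:num}
\begin{enumerate}
\item $\delta_\ell(\rho)\ge\min(\rho,\nu_\ell)+\eps/2$.
\item If $\rho\ge2$ and $\ell\ge3$, then $\delta_\ell(\rho)\ge\min(\rho,\nu_\ell)+1$, unless $\ell=5$ and $\nu_4=\nu_5$.
\item $\delta_\ell\ge\fl{\ell/2}+\eps/2$, and $\delta_3,\delta_4\ge3$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $N_j=\#\{m'\in I_\ell:2^j\mid m'-m\}-2\fl{l/2^j}$. Apart from the term in $\eps$, we have $\delta_\ell(\rho)=\int_0^\rho N_{\lceil\rho'\rceil}\,d\rho'$. Since $\#I_\ell>3l$, we have $N_j\ge\fl{l/2^j}$. Hence $N_j\ge0$ always, and $N_j\ge1$ for $j\le\nu_\ell$. This gives (1).

For $\ell\ge3$ and $\ell\ne5$ we have $N_1\ge\fl{(\ell+l)/2}-2\fl{l/2}\ge2$. If $\ell=5$ and $N_1=N_2=1$, then the middle one of the seven differences $m'-m$ is the only one divisible by $4$. It comes from $I_4$, so $\nu_4=\nu_5$. This gives (2).

Finally, $\delta_\ell-\eps/2\ge v((\ell+l)!)-2v(l!)$. This is at least $v(\ell!)-v(l!)\ge\fl{\ell/2}$, and it equals $3$ for $\ell=3,4$.
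\end{proof}

The definitions give the symmetry
\begin{equation}\label{eq:sym}
d_{m-2j}+d^*_{m+j}=2h\qquad(j\in\Z).
\end{equation}
Consequently, if $m'\ne m$ has a corner in $(h-\ell,h+\ell)$, then
\begin{equation}\label{eq:corner}
v(m'-m)\le\nu_\ell,\quad\text{and}\quad v(m'-m)\le\nu_\ell-1\ \text{ if that corner is }d_{m'}^*.
\end{equation}
Put $S=S_m(\xi)=(\gamma_h+\gamma_{h+1})/2$.

\begin{lem}\label{lem:dual}
At the point $(m,\rho)$ we have
$$\gamma_{h+\ell}-S\ge\delta_\ell(\rho)-\rho\quad(\ell\ge1),\qquad S-\gamma_{h+1-\ell}\ge\delta_\ell(\rho)-\rho\quad(1\le\ell\le h).$$
If $\rho\ge\nu_\ell$, then both left sides equal $\delta_\ell-\rho$. If $\xi$ is any point with $\br m_\xi=\rho>\nu_\ell$, then $\kappa_j(\xi)=\kappa_j(m,\rho)$ for $|j-h|<\ell$.
\end{lem}
\begin{proof}
The left sides are $\frac12\kappa_h+\kappa_{h\pm1}+\dots+\kappa_{h\pm(\ell-1)}$. The corners $h_{m'}$ contribute $-\rho-2\sum_{j\le l}\min(\rho,v(j))$. The corners $d_{m'}$ on the given side of $h$ contribute their own terms of $\delta_\ell(\rho)$.

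For a corner $d_{m'}$ on the other side, the term of $\delta_\ell(\rho)$ vanishes unless $m'=m-2j$ for some $j$. In that case \eqref{eq:sym} supplies the corner $d_{m+j}^*$ on the given side. It contributes $1+\min(\rho,v(j))\ge\min(\rho,v(2j))$, with equality if $\rho\ge v(2j)$. A corner $d_{m'}=h$ is counted half in each way. This proves the first two assertions, and the last follows from \eqref{eq:corner}.
\end{proof}

\begin{lem}\label{lem:centre}
At the integer point $m$ we have $S=m+\eps(4m+1)/2$. The hull there passes through $(d_m,\Gamma_{d_m})$ and $(d_m^*,\Gamma_{d_m^*})$, and has slope $S$ between them. Both are vertices if $\eps>0$. If $\eps=0$ and $m\ge2$, then $d_m$ is still a vertex.
\end{lem}
\begin{proof}
It is enough to compute $S$ for $\eps=0$. By \eqref{eq:sym}, $\kappa_{h+j}=\kappa_{h-j}$ for $0<j<h$, except that $\kappa_{d_m^*}=\kappa_{d_m}+1$. So $\gamma_1+\gamma_{2h}=2S+1$. Now $\gamma_1=0$, while
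\begin{align*}
\gamma_{2h}&=\fl{3m/2}+1+\sum_{2m<m'\le3m}v(m'-m)-\sum_{3m/2<m'\le2m}v(m'-m)\\
&=\fl{3m/2}+1+m-\fl{m/2}=2m+1.
\end{align*}
The other assertions follow from Lemmas~\ref{lem:dual} and \ref{lem:num}(1) with $\rho$ large. For the last one, apply Lemma~\ref{lem:num}(2) to $\ell=h-d_m+1\ge3$, for which $\nu_{\ell-1}<\nu_\ell=\infty$.
\end{proof}

\subsection{The edges}
Suppose that $\eps>0$. Let $\ell_m(\rho)$ be the largest $\ell\ge0$ minimizing $\sum_{j=1}^\ell(\delta_j-\rho)$. Let $B_m(\rho)$ be the open interval with centre $h_m$ and radius $\ell_m(\rho)$. The function $\ell_m$ is non-decreasing and right continuous. If $\ell=\ell_m(\rho)\ge1$, then
\begin{equation}\label{eq:sep}
\nu_\ell<\delta_\ell\le\rho.
\end{equation}

By Lemmas~\ref{lem:dual} and \ref{lem:num}(1), the part of slope $S$ of the hull at $(m,\rho)$ lies exactly over the closure of $B_m(\rho)$. For $n\in B_m(\rho)$ and $i=|n-h_m|$ we therefore have
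\begin{equation}\label{eq:gap}
e_n(m,\rho)=\max_{\ell>i}\sum_{j=i+1}^\ell(\rho-\delta_j).
\end{equation}

\begin{prop}\label{prop:edges}
Let $\eps>0$, and let $\xi$ be any point.
\begin{enumerate}
\item If $m\ge1$ and $n\in B_m(\br m_\xi)$, then $n$ is not a vertex at $\xi$, and $e_n(\xi)\ge e_n(m,\br m_\xi)$.
\item The interior of each edge of length at least $2$ is $B_m(\br m_\xi)$ for some $m\ge1$. For this $m$ the edge has slope $S_m(\xi)$, and equality holds in (1).
\end{enumerate}
\end{prop}
\begin{proof}
The height of $\Gamma_n$ above a chord depends only on the $\kappa_j$ strictly between the ends of the chord, and it is a decreasing function of them. So (1) follows from \eqref{eq:sep} and the last assertion of Lemma~\ref{lem:dual}.

Let $B$ be the interior of an edge of length at least $2$. It contains some $h_m$ with $m\ge1$, since otherwise $\kappa_j>0$ throughout $B$. Choose such an $m$ with $\rho=\br m_\xi$ maximal. Passing from $\xi$ to $(m,\rho)$ replaces each $\br{m'}$ by $\min(\rho,\br{m'})$. By \eqref{eq:kappa} and the choice of $m$, this does not increase $\kappa_j$ for $j\in B$. Hence $B$ contains no vertex at $(m,\rho)$, so $B\subset B_m(\rho)$. By (1) the two intervals are equal. The $\kappa_j$ on this interval agree at the two points, which gives the remaining assertions.
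\end{proof}

\section{Bounds for minors}\label{sec:minors}
\subsection{Nested discs}
Let $\eps>0$, fix $n$, and put $\CM=\{m\ge1:d_m<n<d_m^*\}$. This is the set of zeros of $g_n$. For $m\in\CM$ let $\theta_m$ be the least $\rho$ with $n\in B_m(\rho)$. Put $\xi_m=(m,\theta_m)$, and let $Z_m$ be the disc $v(y-m)\ge\theta_m$. We write $\xi\in Z_m$ if $\br m_\xi\ge\theta_m$. By \eqref{eq:sep} and Lemma~\ref{lem:num}(3),
\begin{equation}\label{eq:theta}
\theta_m>\fl{(|n-h_m|+1)/2}.
\end{equation}
Primed quantities below refer to $m'$, and $i'=|n-h_{m'}|$.

\begin{lem}\label{lem:discs}
Let $m\in\CM$.
\begin{enumerate}
\item If $m\in Z_{m'}$ with $m'\ne m$, and $b=v(m-m')$, then
$$\theta_m\ge1+b+\sum_{\ell\ge i'+2}(b-\delta'_\ell)_+.$$
\item Suppose that $\xi\in Z_m$, and that $\xi\notin Z_{m'}$ for every $m'\ne m$ in $\CM\cap Z_m$. Then $n$ lies in an edge of slope $S_m(\xi)$ at $\xi$.
\item If $\rho=\br m_\xi<\theta_m$, then $\theta_m-\rho-e_n(\xi_m)\ge\min(1,\theta_m-\rho)-e_n(\xi)$.
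\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $|h_m-h_{m'}|\ge2^{b+1}$. So \eqref{eq:theta} gives $\theta_m>2^b-\fl{i'/2}$. Applied to $m'$, it gives $\fl{i'/2}\le b-1$.

In the expression $b+\sum_{\ell\ge2}(b-\delta'_\ell)_+$, replace $\delta'_\ell$ by its lower bound $3$ for $\ell=3,4$, and by $\fl{\ell/2}$ otherwise. The result is $1,3,6,13$ for $b=1,2,3,4$, and at most $b^2$ in general. Hence it is at most $2^b-1$. This suffices if $i'\le1$. If $i'\ge2$, then the term $\ell=2$, which is $b-1$, is not needed and makes up for $\fl{i'/2}$.

(2) By Proposition~\ref{prop:edges}, the edge containing $n$ has interior $B_{m'}(\br{m'}_\xi)$ for some $m'$ with $\xi\in Z_{m'}$, and this interval contains $h_m$. Suppose that $m'\ne m$. Then \eqref{eq:corner} and \eqref{eq:sep} give $v(m-m')<\br{m'}_\xi$. Hence $v(m-m')=\br m_\xi\ge\theta_m$, contrary to the hypothesis.

(3) We may assume that $e_n(\xi_m)>0$. Apply Proposition~\ref{prop:edges} at the points $(m,\rho')$ with $\rho'$ increasing to $\theta_m$. Using (1) and continuity, we find $m'\ne m$ such that $m\in Z_{m'}$ and $e_n(\xi_m)=e_n(m',b)$, where $b=v(m-m')$.

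If $\rho\ge b$, then $\br{m'}_\xi\ge b$. So $e_n(\xi)\ge e_n(m',b)$ by Proposition~\ref{prop:edges} and \eqref{eq:gap}, and we are done.

If $\rho<b$, then $\br{m'}_\xi=\rho$. We have $e_n(\xi)\ge\rho-\delta'_{i'+1}$. Indeed, when the right side is positive, Lemma~\ref{lem:dual} shows that it is the height of $\Gamma_n$ above the chord with ends $h_{m'}\pm(i'+1)$. By \eqref{eq:gap} and (1),
$$\rho+e_n(\xi_m)-e_n(\xi)\le b+\sum_{\ell\ge i'+2}(b-\delta'_\ell)_+\le\theta_m-1.\qedhere$$
\end{proof}

\subsection{The induction}
For a rational function $\psi$ and a disc $Z=\{v(y-c)\ge\rho\}$, let $\psi_Z$ be the sum of the principal parts of $\psi$ at its poles in $Z$. This is the negative part of the Laurent expansion of $\psi$ just outside $Z$. Hence
\begin{equation}\label{eq:ML}
v_\xi(\psi_Z)\ge v_{(c,\rho)}(\psi)+\rho-v_\xi(y-c)
\end{equation}
whenever $\xi=(c,\rho)$ or $v_\xi(y-c)<\rho$.

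For an $n\times n$ minor $f$ of $U$ we write
\begin{equation}\label{eq:pf}
f/g_n=Q+\sum_{m\in\CM}\phi_m,
\end{equation}
where $Q$ is a polynomial and $\phi_m$ is the principal part at $m$.

In the next theorem only, we multiply the entry $U_{jj'}$ by $2^{\eps(j+j')/2}$, and $g_n$ by $2^{\eps n(n-1)/2}$. Then $v_\xi(g_n)=\Gamma_n(\xi)$.

\begin{thm}\label{thm:minors}
Let $\eps>0$. For every point $\xi$ we have $v_\xi(f)\ge L_n(\xi)$. Moreover $Q$ has integral coefficients, and for $m\in\CM$ and $\rho=\br m_\xi$ we have
\begin{equation}\label{eq:phi}
v_\xi(\phi_m)\ge v_{(m,\rho)}(\phi_m)\ge\min(1,(\theta_m-\rho)_+)-e_n(\xi).
\end{equation}
\end{thm}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. It suffices to prove \eqref{eq:phi}. Indeed $e_n=0$ at the point $(0,0)$, so \eqref{eq:phi} and Proposition~\ref{prop:gauss}(1) show that $Q$ is integral. The bound for $f$ then follows from \eqref{eq:pf}. The first inequality in \eqref{eq:phi} holds because $\phi_m$ is a polynomial in $(y-m)^{-1}$.

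Fix $m\in\CM$ and put $h=h_m$. Let $\eta$ be the constant multiple of $g_h/((y-m)g_{h-1})$ with $\eta(m)=1$. For $\xi\in Z_m$, Lemma~\ref{lem:dual} gives $\gamma_h-\br m=S_m(\xi)-\delta_1$. So by Lemma~\ref{lem:centre},
$$v_\xi(\eta)=S_m(\xi)-m-\eps(4m+1)/2.$$
Let $R$ be the matrix of Lemma~\ref{lem:rank}, rescaled like $U$. Then every entry of $\eta R$ has valuation at least $S_m(\xi)$ at each $\xi\in Z_m$.

Let $F$ be the minor of $U-\eta R$ with the same rows and columns as $f$. It vanishes at $m$ to order at least $n-d_m$. So $\psi=(f-F)/g_n$ has principal part $\phi_m$ at $m$.

Now $f-F$ is a signed sum of products of a minor of $U$ of size $n-j$ and a minor of $\eta R$ of size $j\ge1$. By induction and the convexity of $L$,
\begin{equation}\label{eq:psi}
v_\xi(\psi)\ge\min_{j\ge1}\big(L_{n-j}(\xi)+jS_m(\xi)\big)-\Gamma_n(\xi)\ge-e_n(\xi)
\end{equation}
for every $\xi$ as in Lemma~\ref{lem:discs}(2).

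All poles of $\psi$ in $Z_m$ belong to $\CM$. To see this, note that a pole $m'$ of $\eta$ satisfies $h_{m'}<h\le d_{m'}^*$. If $m'\in Z_m$, then by \eqref{eq:corner} and \eqref{eq:sep} it has no corner in $B_m(\theta_m)$. This interval contains $h$ and $n$, so $h_{m'}<n<d_{m'}^*$.

Consider the maximal discs among the $Z_{m'}$ with $m'\in\CM\cap Z_m$ and $m'\ne m$. They are disjoint. By Lemma~\ref{lem:discs}(1) they lie in $Z_m$ and do not contain $m$. So \eqref{eq:psi} holds at $(m,\rho)$ for $\rho\ge\theta_m$. For each maximal $Z_{m'}$ it also holds at $(m',\rho')$ for $\theta_m\le\rho'<\theta_{m'}$, and hence at $\xi_{m'}$ by continuity.

Let $\rho\ge\theta_m$ and $Z=\{v(y-m)\ge\rho\}$. Then $\phi_m=\psi_Z-\sum\psi_{Z_{m'}}$, where the sum runs over the maximal discs contained in $Z$. By \eqref{eq:ML}, and by Lemma~\ref{lem:discs}(3) applied to $m'$, each term has valuation at least $-e_n(m,\rho)$ at $(m,\rho)$. Thus
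$$v_{(m,\rho)}(\phi_m)\ge-e_n(m,\rho)\qquad(\rho\ge\theta_m).$$
With Proposition~\ref{prop:edges}(1), this gives \eqref{eq:phi} for $\xi\in Z_m$. For $\rho<\theta_m$ it gives $v_{(m,\rho)}(\phi_m)\ge\theta_m-\rho-e_n(\xi_m)$, and Lemma~\ref{lem:discs}(3) finishes the proof.
\end{proof}

\section{Even weights}\label{sec:even}
\subsection{Passage to $\eps=0$}
Fix $n$. Let $\eps$ tend to $0$ along a sequence for which each $\theta_m$ converges and each $\ell_m(\theta_m)$ is constant. From now on $\eps=0$, and $\theta_m$ denotes the limit. For each $m\in\CM$ there is then an $\ell>|n-h_m|$ such that
\begin{equation}\label{eq:limit}
\sum_{j=i+1}^\ell(\theta_m-\delta_j)\ge0\qquad(0\le i<\ell).
\end{equation}

We take $f=C_n$ in \eqref{eq:pf}. By linearity, Theorem~\ref{thm:minors} shows in the limit that $Q$ is integral, that $v_{(0,0)}(\phi_m)\ge\min(1,\theta_m)$, and that
\begin{equation}\label{eq:lower}
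v(C_n(y_0))\ge L_n(y_0)
\end{equation}
for all integers $y_0\ge0$. The last inequality also holds for each $n\times n$ minor of $U$.

We shall consider pairs $(y_0,n)$ of three kinds:
\begin{itemize}
\item[(a)] $n$ is a vertex at $y_0$;
\item[(b)] $y_0\ge1$ and $n=d_{y_0}$;
\item[(c)] $y_0\ge1$ and $n=d_{y_0}^*$.
\end{itemize}
In each case $n$ is a vertex at $y_0$ for all $\eps>0$. So for $m\in\CM$ and $\rho=v(y_0-m)$ we have $\rho\le\theta_m$ and
\begin{equation}\label{eq:circle}
v_{(m,\rho)}(\phi_m)\ge\min(1,\theta_m-\rho).
\end{equation}
Call $m$ \emph{critical} if $\rho=\theta_m$. If $m$ is not critical, then $v(\phi_m(y_0))>0$.

\begin{lem}\label{lem:crit}
In case (c) no $m$ is critical. In cases (a) and (b), if $m$ is critical, then $|n-h_m|\le1$, and there is an $m'$ with $|d_{m'}-h_m|\le1$ and $v(y_0-m')>v(y_0-m)$.
\end{lem}
\begin{proof}
Let $m$ be critical, put $\rho=\theta_m$, and take $\ell$ as in \eqref{eq:limit}. Then $\nu_\ell\le\delta_\ell\le\rho$. By Lemma~\ref{lem:dual}, the interval $(h_m-\ell,h_m+\ell)$ contains no vertex at $(m,\rho)$.

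In case (a), some $\kappa_j$ on this interval must therefore take different values at $y_0$ and at $(m,\rho)$. So some $m'$ with a corner in the interval has $v(y_0-m')>\rho$. In cases (b) and (c), $m'=y_0$ has this property.

Now $v(m'-m)=\rho$. By \eqref{eq:corner} we get $\nu_\ell=\delta_\ell=\rho$, and the corner is not $d_{m'}^*$. This excludes (c). By Lemma~\ref{lem:num}(2), either $\ell\le2$, or $\ell=5$ and $\delta_4>\nu_4=\rho$. The second possibility contradicts \eqref{eq:limit}. So $\ell\le2$, and the corner is $d_{m'}$.
\end{proof}

\begin{lem}\label{lem:unit}
Let $n\equiv1,4,7\bmod8$. Then $\theta_m\ge1$ for all $m\in\CM$. If $(y_0,n)$ is of one of the three kinds and no $m$ is critical, then $v(C_n(y_0))=\Gamma_n(y_0)$.
\end{lem}
\begin{proof}
We have $\theta_m\ge\delta_\ell\ge\fl{\ell/2}$. If $\ell=1$, then $n=h_m$ and $\delta_1=v(m'-m)$, where $d_{m'}=n$. Here $(m,m')$ is $(4l,6l)$ or $(4l+3,6l+5)$, so $\delta_1\ge1$.

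Hence $v_{(0,0)}(\phi_m)>0$ for all $m$, and so $2^{-\beta_n}C_n\equiv Q\cdot2^{-\beta_n}g_n\bmod2$. By Proposition~\ref{prop:gauss}(2), the reduction of $Q$ becomes a non-zero constant at $x=0$ or at $x=1$. Therefore $v(Q(y_0))=0$, and the claim follows from \eqref{eq:pf}.
\end{proof}

\subsection{The Newton polygon}
Let $N(y_0)$ be the lower convex hull of the points $(n,v(C_n(y_0)))$. By \eqref{eq:lower} it lies on or above $L(y_0)$.

\begin{lem}\label{lem:old}
Let $m\ge1$. The first $d_m$ slopes of $N(m)$ are the slopes of $D(X,x)$ in weight $2m+2$, and $N(m)$ meets $L(m)$ at $d_m$. If $m\ge2$, then $v(C_{d_m}(m))=\Gamma_{d_m}(m)$.
\end{lem}
\begin{proof}
Drop the index $m$ from $d_m$, $h_m$ and $d_m^*$. At $y=m$ the operator $U^{(M)}J$ preserves the pairs of polynomials of degree at most $2m$. Its eigenvalues on the quotient have valuation greater than $m$. On the subspace it equals ${\bf T}-{\bf w}$, where ${\bf w}=w\otimes J$ has trace $0$ and square $4^m$.

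Let ${\bf e}$ be the projection onto the $\sigma$-invariants. We have ${\bf T}=3{\bf ew}$ and ${\bf w}(X+{\bf w})^{-1}=(X{\bf w}-4^m)/(X^2-4^m)$. Factoring out $X+{\bf w}$ gives
$$\det(X+{\bf w}-{\bf T})=(X^2-4^m)^{h-d}\prod_\alpha(X^2-\alpha X+2^{2m+1}),$$
where $\alpha$ runs through the $d$ roots of $D$. Each quadratic factor in the product has at most one slope $\le m$, and such a slope equals $v(\alpha)$.

By Lemmas~\ref{lem:crit} and \ref{lem:unit}, $N(m)$ meets $L(m)$ at $d^*$. By Lemma~\ref{lem:centre}, its first $d^*=2(h-d)+d$ slopes are therefore at most $m$. So every $\alpha$ contributes one of them. It follows that the first $d$ slopes are the $v(\alpha)$, and that $N(m)=L(m)$ on $[d,d^*]$. If $m\ge2$, then $d$ is a vertex of $L(m)$, and hence of $N(m)$.
\end{proof}

\begin{prop}\label{prop:vertex}
If $n\ge1$ is a vertex at $y_0$, then $v(C_n(y_0))=\Gamma_n(y_0)$.
\end{prop}
\begin{proof}
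Suppose first that the following condition holds at $y_0$:
\begin{equation}\label{eq:near}
n=d_{m'}\ \text{ for some }m',\text{ and }\ \br{m'}>\br m\ \text{ whenever }|h_m-n|\le1.
\end{equation}
Then $m'\ge2$ and $y_0\equiv m'\bmod2$. We compare the terms of \eqref{eq:pf} at $y_0$ and at $m'$. The two values of $Q$ are congruent. If $|h_m-n|\le1$, then the two values of $\phi_m$ are congruent by \eqref{eq:circle} and \eqref{eq:near}. For the other $m$, both values reduce to zero by Lemma~\ref{lem:crit}. So the claim follows from Lemma~\ref{lem:old} for $m'$.

Suppose now that \eqref{eq:near} fails. By Lemma~\ref{lem:unit}, it suffices to show that $n\equiv1,4,7\bmod8$ and that no $m$ is critical. Since $n$ is a vertex, we have $\kappa_n>0$ and $2\kappa_n+\kappa_{n\pm1}>0$. Formula \eqref{eq:kappa} reads
\begin{align*}
\kappa_{8l}&=0,&\kappa_{8l+1}&=1+\br{6l}+\br{3l}-2\br{4l},\\
\kappa_{8l+2}&=\br{6l+1},&\kappa_{8l+3}&=\br{6l+2}-2\br{4l+1},\\
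\kappa_{8l+4}&=1+\br{3l+1},&\kappa_{8l+5}&=\br{6l+3}-2\br{4l+2},\\
\kappa_{8l+6}&=\br{6l+4},&\kappa_{8l+7}&=1+\br{6l+5}+\br{3l+2}-2\br{4l+3}.
\end{align*}

Thus $8\nmid n$. If $n\equiv3,5\bmod8$, then $\kappa_n>0$ implies \eqref{eq:near}. If $n=8l+2$, then $y_0$ is odd, and $2\kappa_n+\kappa_{n+1}>0$ implies \eqref{eq:near}. If $n=8l+6$, then $y_0$ is even, and $2\kappa_n+\kappa_{n-1}>0$ implies \eqref{eq:near}. Hence $n\equiv1,4,7\bmod8$.

Suppose that $m$ is critical, and take $m'$ as in Lemma~\ref{lem:crit}. Then $v(m'-m)=\br m=\theta_m\ge1$. If $n$ is odd, then $n=h_m$, and the congruence $m'\equiv m\bmod2$ forces $d_{m'}=n$. This gives \eqref{eq:near}, a contradiction.

If $n=8l+4$, then $(m,m')$ is $(4l+1,6l+1)$ or $(4l+2,6l+4)$. In both cases $m'-m=2(m-3l-1)$, so $\br{3l+1}=\theta_m-1$. Then $2\kappa_n+\kappa_{h_m}=0$, again a contradiction.
\end{proof}

\subsection{The main results}
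\begin{proof}[Proof of Theorem~\ref{thm:B}]
For $m=0$ we have $D=X-3x$ and $s_1=0$, and the theorem follows from Corollary~\ref{cor:parity}.

Let $m\ge1$. By \eqref{eq:lower}, Lemma~\ref{lem:old} and Proposition~\ref{prop:vertex}, we have $N(m)=L(m)$ on $[0,d]$. Lemmas~\ref{lem:centre} and \ref{lem:old} then show that the $s_j$ are the slopes of $D(X,x)$. So (2) is Corollary~\ref{cor:parity}.

The least valuation of an $n\times n$ minor of $U^{(M)}(m)$ is a convex function of $n$. Its slopes are integers, by the theory of elementary divisors over $\Z_2[\zeta]$. It lies between $L(m)$ and $N(m)$, which proves (1).

For $m=1$, (3) follows from the formula for $\tau_4$, whose reduction on $v(a)=1$ is that of $a/2$. Let $m\ge2$. For all but finitely many $\lambda\ne0$, every coefficient of $D$ attains its Gauss valuation at a lift $x_0$ of $\lambda$. Then $D(X,x_0)$ has a root $a$ of valuation $s_j$. We have $s_j<m$ by Lemma~\ref{lem:centre}, so $a$ is not exceptional. The reduction in Proposition~\ref{prop:div} vanishes at $\lambda$, so $\Vbar_{k,a}\cong\mu_\lambda\oplus\mu_{\lambda^{-1}}$.
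\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The first assertion follows from parts (1) and (2) of Theorem~\ref{thm:B}. For the second, note that $g_0,\dots,g_7$ are
$$1,\ \ 1,\ \ 2,\ \ 4(y-1),\ \ 8(y-2),\ \ 2^5(y-2)^2,\ \ 2^7(y-2)(y-3),\ \ 2^9(y-3)^2(y-4),$$
and that $\beta_n\ge2n-4$ for $n\ge8$. So the number of slopes $s_j\le1$ is $3$ if $m\ge2$ is even, $4$ if $m\ge3$ is odd, and $2$ if $m=1$.
\end{proof}

\end{document}
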